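# Finite generation of cohomology for extensions of Hopf algebras and tensor categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andruskiewitsch and Natale asked whether an extension of two finite-dimensional Hopf algebras with finitely generated cohomology again has finitely generated cohomology. We prove that in characteristic zero the answer is yes, that the converse holds, and that the Lyndon–Hochschild–Serre spectral sequence degenerates. We prove the corresponding results for all exact sequences of finite tensor categories. This reduces the Etingof–Ostrik conjecture in characteristic zero to the simple case. In positive characteristic we obtain a partial answer, which includes all central extensions. The proofs adapt an idea of Müller, Peña Pollastri and Plavnik: the factors of an exact factorization act on each other only through their universal grading groups.

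## 1. Introduction

The field $k$ is algebraically closed, and Hopf algebras and their modules are finite-dimensional. For a finite tensor category $\mathcal C$, put $\mathrm H^*(\mathcal C,X)=\operatorname{Ext}^*_{\mathcal C}(\mathbf 1,X)$ and $\mathrm H^*(\mathcal C)=\mathrm H^*(\mathcal C,\mathbf 1)$. We say that $\mathcal C$ has *fgc* if $\mathrm H^*(\mathcal C)$ is a finitely generated algebra and every $\mathrm H^*(\mathcal C,X)$ is a finitely generated module over it. A Hopf algebra $H$ has fgc if $\operatorname{Rep}H$ does.

Etingof and Ostrik [EO] conjectured that every finite tensor category has fgc. The cocommutative case is the Friedlander–Suslin theorem [FS]. The general case is open (see [Be]), and it has not even been known whether the conjecture is compatible with extensions. Consider an extension
$$k\to K\to H\xrightarrow{\pi}L\to k,\tag{1}$$
so that $K$ is a normal Hopf subalgebra and $L=H/\!/K:=H/K^+H$.

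> **Question** [AN, Question 1.1]. If $K$ and $L$ have fgc, does $H$ have fgc?

Andruskiewitsch and Natale also point out that it is unclear whether fgc passes from $H$ to $L$.

### Previous results

If $H$ has fgc, then so does $K$ [AAPW, Theorem 3.2.1]. The Question has a positive answer in these cases:

- $K$ is semisimple [AAPW, Lemma 3.2.5].
- The extension is abelian and quasi-split [AN]. This rests on Negron's theorem on Drinfeld doubles [Ne].

There are further results for certain smash products and bosonizations [NWW, A+], and for equivariantization by finite groups [NP]. In characteristic zero I know of no general result in which both $K$ and $L$ may be non-semisimple.

### New results

The *Hopf center* $\mathrm{HZ}(K)$ is the largest central Hopf subalgebra of $K$. The *Hopf cocenter* of $L$ is the cocommutative quotient $\mathrm{HC}(L)=\mathrm{HZ}(L^*)^*$.

**Theorem A.** *Consider an extension (1). Assume that $\operatorname{char}k=0$, or more generally that $\mathrm{HZ}(K)$ and $\mathrm{HC}(L)$ are semisimple. (This holds if $\operatorname{char}k\nmid\dim H$.)*

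1. *$H$ has fgc if and only if $K$ and $L$ have fgc.*
2. *For every $L$-module $X$, the spectral sequence $\mathrm H^s(L,\mathrm H^q(K,X))\Rightarrow \mathrm H^{s+q}(H,X)$ degenerates at $E_2$. No fgc hypothesis is needed for this.*

Now let $\mathcal A\subset\mathcal B$ and $\mathcal C$ be finite tensor categories, and let $\mathcal M$ be an indecomposable exact $\mathcal A$-module category. Following Etingof and Gelaki [EG], an *exact sequence*
$$\mathcal A\to\mathcal B\xrightarrow{F}\mathcal C\boxtimes\operatorname{End}(\mathcal M)\tag{2}$$
is given by a surjective exact monoidal functor $F$ extending the action of $\mathcal A$ on $\mathcal M$, subject to two conditions:

- $\mathcal A=\{X: F(X)\in\operatorname{End}(\mathcal M)\}$.
- The largest subobject of $F(X)$ lying in $\operatorname{End}(\mathcal M)$ comes from a subobject of $X$.

An extension (1) gives an exact sequence $\operatorname{Rep}L\to\operatorname{Rep}H\to\operatorname{Rep}K$ with $\mathcal M=\mathrm{Vec}$. We write $U(\mathcal C)$ for the universal grading group scheme of $\mathcal C$, defined in §4.

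**Theorem B.** *Consider an exact sequence (2). Assume that $\operatorname{char}k=0$, or more generally that $U(\mathcal C)$ is reduced and $U(\mathcal A^*_{\mathcal M})$ is linearly reductive.*

1. *$\mathcal B$ has fgc if and only if $\mathcal A$ and $\mathcal C$ have fgc. In that case the Krull dimension of $\mathrm H^*(\mathcal B)$ is the sum of those of $\mathrm H^*(\mathcal A)$ and $\mathrm H^*(\mathcal C)$.*
2. *The algebra $\mathrm H^*(\mathcal C)$ lifts to a graded algebra $\mathcal H^*$ with components in $\mathcal A$, and for $X\in\mathcal A$,*
$$\mathrm H^n(\mathcal B,X)\cong\bigoplus_{s+q=n}\mathrm H^s(\mathcal A,\mathcal H^q\otimes X).$$

Dimensions multiply in (1), and Frobenius–Perron dimensions multiply in (2) [EG, §3]. A finite tensor category other than $\mathrm{Vec}$ has dimension at least $2$. Induction therefore gives the following.

**Corollary.** *In characteristic zero, the Etingof–Ostrik conjecture holds if and only if it holds for the categories $\mathcal B$ that admit no exact sequence (2) with $\mathcal A,\mathcal C\ne\mathrm{Vec}$. It holds for all Hopf algebras if and only if it holds for simple ones.*

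**Theorem C.** *Let $\operatorname{char}k=p>0$, and consider an extension (1) in which $L$ has fgc. Then $H$ has fgc in each of these cases:*

1. *$K$ is central in $H$.*
2. *$\mathrm{HC}(L)$ is semisimple and $K/\!/\mathrm{HZ}(K)$ has fgc.*

*In particular, every $\mathbb N$-graded Hopf algebra with degree-zero part $k$ has fgc.*

The last statement does not require cocommutativity, which is assumed in Wilkerson's theorem [Wi]. I do not settle the Question in full in positive characteristic. For example, arbitrary abelian extensions are not covered.

### The idea

Müller, Peña Pollastri and Plavnik [MPP, §3] showed that in an exact factorization of fusion rings, the adjoint subring of each factor acts trivially on the other factor. The mutual actions therefore pass through the universal grading groups. Etingof, Nikshych and Ostrik [ENO] combined this with a study of associators, still in the semisimple case.

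We prove non-semisimple forms of this principle, for Hopf algebras in §3 and for tensor categories in §4. Section 3 already answers the Question in characteristic zero by an elementary argument. Section 5 proves Theorems A and B independently of §3, and §6 proves Theorem C.

## 2. Preliminaries

We follow [EGNO]. Tensor functors are exact. Tensor subcategories are full and closed under subquotients, sums, tensor products and duals. An object is *trivial* if it is a direct sum of copies of $\mathbf 1$. In a finite tensor category, projective and injective objects coincide and form a tensor ideal.

The algebra $\mathrm H^*(\mathcal C)$ is graded commutative and connected. So fgc means that every $\mathrm H^*(\mathcal C,X)$ is a noetherian $\mathrm H^*(\mathcal C)$-module, and it suffices to check this for simple $X$. The next lemma is standard; compare [NP].

**Lemma 2.1.**

(a) *If $\mathcal C$ and $\mathcal D$ have fgc, so does $\mathcal C\boxtimes\mathcal D$.*

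(b) *If a tensor functor $T:\mathcal C\to\mathcal D$ preserves projectives and $\mathcal C$ has fgc, then $\mathcal D$ has fgc, and $\mathrm H^*(\mathcal D)$ is finite over $\mathrm H^*(\mathcal C)$.*

(c) *A tensor functor $T:\mathcal C\to\mathcal D$ preserves projectives if some nonzero projective $Q\in\mathcal D$ is a subquotient of an object $T(X)$.*

(d) *Let a finite group scheme $G$ act on a finitely generated graded commutative algebra $R$, and compatibly on a finitely generated module $M$. Then $M^G$ is a noetherian $R^G$-module.*

*Proof.* (a) Apply the Künneth formula to the simple objects $X\boxtimes Y$.

(b) Let $T^r$ be the right adjoint of $T$. Applying $T$ to a projective resolution of $\mathbf 1$ gives an isomorphism of $\mathrm H^*(\mathcal C)$-modules $\mathrm H^*(\mathcal D,W)\cong\mathrm H^*(\mathcal C,T^rW)$.

(c) The subquotients of objects $T(X)$ form a tensor subcategory $\mathcal D_0$. Surjective tensor functors preserve projectives [EGNO, Theorem 6.1.16], so $T$ sends projectives to projectives of $\mathcal D_0$. If $P$ is projective in $\mathcal D_0$, the epimorphism $Q^*\otimes Q\otimes P\to P$ splits. Hence $P$ is projective in $\mathcal D$.

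(d) By Noether's theorem for finite group schemes [Mo, §4.2], $R$ is finite over the finitely generated algebra $(R^{\rm ev})^G$. ∎

## 3. The structure of a Hopf algebra extension

We use Sweedler notation and the following consequences of the Nichols–Zoeller freeness theorem (see [Mo, Chapter 3]).

- A Hopf subalgebra $N\subset H$ is normal if and only if $N^+H$ is a two-sided ideal. In that case $N$ is the algebra of coinvariants of $H\to H/\!/N$.
- For any surjective Hopf map $f:N\to N'$, we have $\dim N=\dim N^{\mathrm{co}f}\cdot\dim N'$.

Recall also that a sub-bialgebra of a finite-dimensional Hopf algebra is a Hopf subalgebra.

**Proposition 3.1.** *Consider an extension (1) in any characteristic, and let $Z=\mathrm{HZ}(K)$. There is a Hopf subalgebra $N\subset H$, commuting elementwise with $K$, such that:*

1. *$H'=KN$ is normal in $H$, and $H/\!/H'\cong\mathrm{HC}(L)$.*
2. *$Z$ is central in $H'$, and $H'/\!/Z\cong (K/\!/Z)\otimes L'$, where $L'=\pi(N)$.*

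*Proof.* Define $\delta:H\to H\otimes L$ by $\delta(h)=h_1S(h_3)\otimes\pi(h_2)$. For $a\in K$,
$$\delta(ha)=h_1a_1S(a_2)S(h_3)\otimes\pi(h_2)=\varepsilon(a)\delta(h).$$
So $\delta$ kills $HK^+=\ker\pi$ and descends to a left coaction of $H$ on $L$. Since $\pi(ah)=\varepsilon(a)\pi(h)$, it follows that
$$a_1h_1S(h_3)S(a_2)\otimes\pi(h_2)=\delta(ah)=\varepsilon(a)\delta(h).$$
Thus every matrix coefficient $c$ of this coaction satisfies $a_1cS(a_2)=\varepsilon(a)c$. Hence $ac=a_1cS(a_2)a_3=ca$.

Let $N$ be the Hopf subalgebra generated by these coefficients and by $Z$. It commutes with $K$. Its image $L'$ is generated by the coefficients of the adjoint coaction $l\mapsto l_1S(l_3)\otimes l_2$ of $L$.

We claim that $L'^+L$ is the kernel of $g:L\to\mathrm{HC}(L)$. This is a description of the cocenter in the manner of Chirvasitu and Kasprzak [CK]; here is a proof. We have $g(l_1)\otimes l_2=g(l_2)\otimes l_1$. Hence $g(l_1S(l_3))\otimes l_2=1\otimes l$, and $g$ kills $L'^+L$.

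Conversely, the quotient map $q:L\to L/L'^+L$ satisfies
$$q(l_1)\otimes l_2=q(l_1S(l_3)l_4)\otimes l_2=q(l_2)\otimes l_1 .$$
So $V=(L'^+L)^\perp$ is central in $L^*$. Also $\Delta V\subset V\otimes L^*$, because $L'^+L$ is a right ideal. Therefore $\Delta V$ commutes with $\Delta(L^*)$ and with $L^*\otimes1$, and these generate $L^*\otimes L^*$. Thus the coefficient coalgebra of the comodule $V$ is central. It contains $V$, so $V\subset\mathrm{HZ}(L^*)$. This proves the claim.

Now $H'^+H=\pi^{-1}(L'^+L)$ is the kernel of $H\to\mathrm{HC}(L)$, which gives part 1.

The intersection $K\cap N$ is a central Hopf subalgebra of $K$ containing $Z$, so it equals $Z$. It commutes with both $K$ and $N$. The surjections $N\to L'$ and $H'\to L'$ have coinvariants $Z$ and $K$ respectively. Hence $N/\!/Z\cong L'$ and $\dim H'=\dim K\cdot\dim L'$. Multiplication gives a surjective Hopf map $(K/\!/Z)\otimes(N/\!/Z)\to H'/\!/Z$, and the dimensions agree. This gives part 2. ∎

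**Corollary 3.2.** *Suppose that $\mathrm{HC}(L)$ is semisimple and that $L$ and $K/\!/Z$ have fgc. Then $H'/\!/Z$ has fgc. If $H'$ has fgc, then so does $H$.*

*Proof.* The Hopf subalgebra $L'$ has fgc by Lemma 2.1(b), so $H'/\!/Z$ has fgc by Lemma 2.1(a). Write $\mathrm{HC}(L)=kG$, with $G$ a linearly reductive finite group scheme. Then $G$ acts on $\mathrm H^*(H',W)$ for every $H$-module $W$, compatibly with cup products, and $\mathrm H^*(H,W)=\mathrm H^*(H',W)^G$. Apply Lemma 2.1(d). ∎

In characteristic zero, $Z$ and $\mathrm{HC}(L)$ are semisimple. Then $K/\!/Z$ is a direct factor of the algebra $K$ containing the principal block, so it has fgc exactly when $K$ does. The same holds for $H'/\!/Z$ and $H'$. Corollary 3.2 therefore answers the Question in characteristic zero.

## 4. The adjoint object in an exact factorization

### Universal gradings

Let $\mathcal E(\mathcal C)$ be the tensor subcategory of the Drinfeld center $\mathcal Z(\mathcal C)$ consisting of objects whose underlying object is trivial. Any half-braiding evaluated on a trivial object is the canonical flip. So the forgetful functor $\omega:\mathcal E(\mathcal C)\to\mathrm{Vec}$ is a symmetric fiber functor, and
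$$\mathcal E(\mathcal C)=\operatorname{Rep}U(\mathcal C)$$
for a finite group scheme $U(\mathcal C)$. For a fusion category this is the usual universal grading group.

For $\mathcal C=\operatorname{Rep}K$, the objects of $\mathcal E(\mathcal C)$ are the Yetter–Drinfeld modules with trivial action. These are the comodules with central coefficients. Hence
$$\mathcal O(U(\operatorname{Rep}K))\cong\mathrm{HZ}(K).\tag{3}$$

### The adjoint object

The *adjoint object* $\mathbb A_{\mathcal C}=\int_{Y\in\mathcal C}Y\otimes Y^*$ represents the functor
$$W\mapsto\operatorname{Nat}_{Y\in\mathcal C}(W\otimes Y,\,Y).$$
Let $P$ be a projective generator of $\mathcal C$. Such a natural transformation is the same as a morphism $W\otimes P\to P$ commuting with $\operatorname{End}(P)$. Thus $\mathbb A_{\mathcal C}$ is a subobject of $P\otimes P^*$ cut out by finitely many equations. In particular, it has the same universal property for $W$ in any larger tensor category.

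Let $\mathcal C,\mathcal D$ be tensor subcategories of a finite tensor category $\mathcal F$. They form an *exact factorization* if $\otimes:\mathcal C\boxtimes\mathcal D\to\mathcal F$ is an equivalence of abelian categories (compare [BG]). Taking duals shows that this condition is symmetric in $\mathcal C$ and $\mathcal D$.

In [MPP], the adjoint subring is studied through the element $\sum_c cc^*$. The next proposition concerns its categorical counterpart. For $\mathcal D=\mathrm{Vec}$, the proof is the usual construction of the half-braiding on the adjoint object.

**Proposition 4.1.** *If $\mathcal C,\mathcal D$ form an exact factorization of $\mathcal F$, then $\mathbb A_{\mathcal C}$ lifts to an object of $\mathcal Z(\mathcal F)$.*

*Proof.* Write $\mathbb A=\mathbb A_{\mathcal C}$. For $W,X\in\mathcal F$, call a natural transformation $\theta_Y:W\otimes Y\to X\otimes Y$ (with $Y\in\mathcal F$) *$\mathcal D$-linear* if $\theta_{Y\otimes D}=\theta_Y\otimes\mathrm{id}_D$ for all $D\in\mathcal D$. By the universal property of $\mathcal C\boxtimes\mathcal D\simeq\mathcal F$, a natural transformation defined for $Y\in\mathcal C$ has a unique $\mathcal D$-linear extension to $\mathcal F$.

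Thus there is a universal $\mathcal D$-linear transformation $a_Y:\mathbb A\otimes Y\to Y$. Since $\operatorname{Hom}(W,X\otimes\mathbb A)=\operatorname{Hom}(X^*\otimes W,\mathbb A)$, the rule
$$f\mapsto(\mathrm{id}_X\otimes a_Y)(f\otimes\mathrm{id}_Y)$$
is a bijection from $\operatorname{Hom}(W,X\otimes\mathbb A)$ to the $\mathcal D$-linear transformations $W\otimes Y\to X\otimes Y$.

For fixed $X\in\mathcal F$, the transformation $Y\mapsto a_{X\otimes Y}$ is $\mathcal D$-linear. So there is a unique $\sigma_X:\mathbb A\otimes X\to X\otimes\mathbb A$ with
$$a_{X\otimes Y}=(\mathrm{id}_X\otimes a_Y)(\sigma_X\otimes\mathrm{id}_Y).\tag{4}$$
Uniqueness shows that $\sigma$ is natural, that $\sigma_{\mathbf 1}=\mathrm{id}$, and that $\sigma_{X\otimes X'}=(\mathrm{id}\otimes\sigma_{X'})(\sigma_X\otimes\mathrm{id})$. In a rigid category these properties force $\sigma$ to be invertible. ∎

Taking $\mathcal D=\mathrm{Vec}$ gives an object $(\mathbb A,\sigma)$ of $\mathcal Z(\mathcal C)$.

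**Lemma 4.2.** *An object $(X,c)\in\mathcal Z(\mathcal C)$ that centralizes $(\mathbb A,\sigma)$ lies in $\mathcal E(\mathcal C)$.*

*Proof.* The hypothesis says that $\sigma_X=c_{\mathbb A}^{-1}$. By (4) with $Y=\mathbf 1$ and the naturality of $c$,
$$a_X=(\mathrm{id}_X\otimes a_{\mathbf 1})\,c_{\mathbb A}^{-1}=a_{\mathbf 1}\otimes\mathrm{id}_X.$$
So the structure map $\mathbb A\to X\otimes X^*$ of the end vanishes on $\ker a_{\mathbf 1}$.

We now use a device from [Sh]. Write $\mathcal C=\Lambda\text{-mod}$ as an abelian category. Identify $\mathcal C\boxtimes\mathcal C^{\rm op}$ with $\Lambda$-bimodules by $Y\boxtimes Y'\mapsto\operatorname{Hom}_k(Y',Y)$. The functor $\Phi(Y\boxtimes Y')=Y\otimes Y'^*$ is exact and kills no simple object, so it is faithful.

The end is a finite limit, so $\Phi$ takes $\Lambda=\int_Y\operatorname{End}_k(Y)$ to $\mathbb A$. It takes the action map $\Lambda\to\operatorname{End}_k(Y)$ to the structure map $\mathbb A\to Y\otimes Y^*$. By exactness and faithfulness, the annihilator in $\Lambda$ of the simple module $\mathbf 1$ annihilates $X$. Hence $X$ is trivial. ∎

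**Proposition 4.3.** *If $U(\mathcal C)$ is reduced, then the tensor subcategory of $\mathcal C$ generated by $\mathbb A_{\mathcal C}$ contains a nonzero projective object of $\mathcal C$.*

*Proof.* In this proof a prime denotes the Müger centralizer in $\mathcal Z(\mathcal C)$. The center is factorizable [EGNO, §8.6]. So by Shimizu's double centralizer theorem [Sh, Theorem 1.1 and §4], every tensor subcategory $\mathcal T\subset\mathcal Z(\mathcal C)$ satisfies $\mathcal T''=\mathcal T$.

Let $\mathcal T$ be generated by $(\mathbb A,\sigma)$. Lemma 4.2 gives $\mathcal T'\subset\mathcal E(\mathcal C)$, and hence $\mathcal E(\mathcal C)'\subset\mathcal T$. It suffices to find a nonzero object of $\mathcal E(\mathcal C)'$ that is projective in $\mathcal C$.

The half-braiding of $V\in\mathcal E(\mathcal C)$ is an invertible element of $\operatorname{End}_k(\omega V)\otimes\operatorname{End}(\mathrm{id}_{\mathcal C})$. These elements are natural and multiplicative in $V$. So they define a point of $U(\mathcal C)$ with values in the commutative algebra $\operatorname{End}(\mathrm{id}_{\mathcal C})$.

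Since $U(\mathcal C)$ is a constant group, this point is a family of orthogonal idempotents with sum $1$. It gives a decomposition $\mathcal C=\bigoplus_g\mathcal C_g$, where $\mathcal C_g$ consists of the objects on which the half-braiding of each $V$ is given by the action of $g$ on $\omega V$. The hexagon axiom gives $\mathcal C_g\otimes\mathcal C_h\subset\mathcal C_{hg}$. An object of $\mathcal Z(\mathcal C)$ whose underlying object lies in $\mathcal C_e$ centralizes $\mathcal E(\mathcal C)$.

Let $P$ be the projective cover of $\mathbf 1$ in $\mathcal Z(\mathcal C)$. The forgetful functor is surjective [EGNO, §7.13], so $P$ is projective in $\mathcal C$. Its component $P_e$ is nonzero, because $P$ surjects onto $\mathbf 1$. The half-braiding of $P$ preserves $P_e$ for degree reasons. So $P_e$ is the required object. ∎

## 5. Proofs of Theorems A and B

Fix an exact sequence (2) satisfying the hypotheses of Theorem B. In characteristic zero every finite group scheme is reduced and linearly reductive, so the hypotheses on $U$ hold automatically.

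### Step 1. The exact factorization

Write $\mathcal M=\mathcal A_R$, the category of right modules over an algebra $R\in\mathcal A$. We use two results of [EG, §§2–3]:

- The natural functor $\mathcal B_R=\mathcal B\boxtimes_{\mathcal A}\mathcal M\to\mathcal C\boxtimes\mathcal M$ is an equivalence of $\mathcal B$-module categories.
- This module category is exact and indecomposable.

Thus the bimodule categories $\mathcal D={}_R\mathcal A_R\subset\mathcal F={}_R\mathcal B_R$ are finite tensor categories. Up to reversing the tensor product, $\mathcal D$ is $\mathcal A^*_{\mathcal M}$. Put $G=U(\mathcal D)$, which is linearly reductive by hypothesis.

Right multiplication by $\mathcal C$ on $\mathcal C\boxtimes\mathcal M$ commutes with $\mathcal B$. It therefore defines a tensor functor $\mathcal C\to\mathcal F$, and the inverse of the equivalence above is
$$\mathcal M\boxtimes\mathcal C\xrightarrow{\ \sim\ }\mathcal B_R,\qquad M\boxtimes Y\mapsto M\otimes_RY.\tag{5}$$
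Passing to left $R$-modules in (5) gives $\mathcal D\boxtimes\mathcal C\simeq\mathcal F$. So $\mathcal C$ and $\mathcal D$ form an exact factorization of $\mathcal F$, as in [BG]. In particular, every object of $\mathcal C\cap\mathcal D$ is trivial.

### Step 2. A category that commutes with $\mathcal A$

Let $\mathcal Z(\mathcal A;\mathcal B)$ be the category of objects of $\mathcal B$ equipped with a half-braiding against $\mathcal A$. It is a finite tensor category, being dual to $\mathcal A\boxtimes\mathcal B^{\rm rev}$ with respect to the exact module category $\mathcal B$. There is a tensor functor
$$\Theta:\mathcal Z(\mathcal A;\mathcal B)\to\mathcal F,\qquad V\mapsto V\otimes R,$$
where the left $R$-action uses the half-braiding. By Schauenburg's theorem [Sc], the same formula gives tensor equivalences $\mathcal Z(\mathcal B)\simeq\mathcal Z(\mathcal F)$ and $\mathcal Z(\mathcal A)\simeq\mathcal Z(\mathcal D)$.

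Define the tensor subcategory
$$\mathcal P=\{V\in\mathcal Z(\mathcal A;\mathcal B):\Theta V\in\mathcal C\}.$$
The half-braidings make
$$T:\mathcal A\boxtimes\mathcal P\to\mathcal B,\qquad X\boxtimes V\mapsto X\otimes V$$
a tensor functor.

**Lemma 5.1.** *Both $\Theta:\mathcal P\to\mathcal C$ and $T$ preserve projectives.*

*Proof.* By Proposition 4.1 and Schauenburg's theorem, there is $Q\in\mathcal Z(\mathcal B)$ with $Q\otimes R\cong\mathbb A_{\mathcal C}$ in $\mathcal F$. Restricting its half-braiding to $\mathcal A$ makes $Q$ an object of $\mathcal P$. Proposition 4.3 and Lemma 2.1(c) now show that $\Theta:\mathcal P\to\mathcal C$ preserves projectives.

Let $P\in\mathcal A$ and $I\in\mathcal P$ be projective. Then $P\otimes R$ is projective in $\mathcal M$, and $\Theta I$ is projective in $\mathcal C$. By (5),
$$(P\otimes R)\otimes_R\Theta I\cong P\otimes I\otimes R$$
is projective in $\mathcal B_R$. It is therefore a summand of $P'\otimes R$ for some projective $P'\in\mathcal B$, so it is projective in $\mathcal B$.

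By the half-braiding of $I$, this object is isomorphic in $\mathcal B$ to $P\otimes R\otimes I$. The monomorphism $P\to P\otimes R$ splits, since $P$ is injective in $\mathcal A$. Hence $P\otimes I$ is projective in $\mathcal B$. Every indecomposable projective of $\mathcal A\boxtimes\mathcal P$ has the form $P\boxtimes I$, so $T$ preserves projectives. ∎

### Step 3. The cohomology of $\mathcal P$

Let $\mathcal E\subset\mathcal P$ consist of the objects whose underlying object lies in $\mathcal A$. These are the $V\in\mathcal Z(\mathcal A)$ with $\Theta V\in\mathcal C\cap\mathcal D$. So Schauenburg's equivalence identifies $\mathcal E$ with $\mathcal E(\mathcal D)=\operatorname{Rep}G$, with fiber functor $\operatorname{Hom}(\mathbf 1,\Theta(-))$. In particular, $\mathcal E$ is semisimple.

For $V\in\mathcal B$, let $\Gamma V$ be the largest subobject of $V$ lying in $\mathcal A$. For $X\in\mathcal A$, adjunction gives
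$$\Gamma(V\otimes X)=\Gamma V\otimes X,\qquad \Gamma(X\otimes V)=X\otimes\Gamma V.$$
Hence a half-braiding on $V$ restricts to $\Gamma V$, and we obtain a functor $\Gamma:\mathcal P\to\mathcal E$. Since $R\in\mathcal A$, every morphism $R\to V\otimes R$ lands in $\Gamma V\otimes R$. Regarding $\Gamma V$ as a $G$-module, we therefore have, for $V\in\mathcal P$,
$$\operatorname{Hom}_{\mathcal C}(\mathbf 1,\Theta V)=\Gamma V,\qquad \operatorname{Hom}_{\mathcal P}(\mathbf 1,V)=(\Gamma V)^G.$$

Apply this to an injective resolution $J^\bullet$ of $V$ in $\mathcal P$. By Lemma 5.1, $\Theta J^\bullet$ is an injective resolution in $\mathcal C$. So $\mathrm H^*(\mathcal C,\Theta V)=\mathrm H^*(\Gamma J^\bullet)$ is a $G$-module, and
$$\mathrm H^*(\mathcal P,V)=\mathrm H^*(\mathcal C,\Theta V)^G.\tag{6}$$
Cup products are induced by the inclusions $\Gamma J\otimes\Gamma J'\subset\Gamma(J\otimes J')$. These are morphisms in $\mathcal E$, so cup products are $G$-equivariant.

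### Step 4. If $\mathcal A$ and $\mathcal C$ have fgc, so does $\mathcal B$

By (6) and Lemma 2.1(d), $\mathcal P$ has fgc. So $\mathcal A\boxtimes\mathcal P$ has fgc. By Lemmas 5.1 and 2.1(b), $\mathcal B$ has fgc, and $\mathrm H^*(\mathcal B)$ is finite over $\mathrm H^*(\mathcal A)\otimes\mathrm H^*(\mathcal C)^G$.

### Step 5. The decomposition

This step uses no fgc hypothesis. Let $I^\bullet$ be an injective resolution of $\mathbf 1$ in $\mathcal P$, and put $\mathcal H^q=\mathrm H^q(\Gamma I^\bullet)\in\mathcal E$. By Step 3, $\mathcal H^*$ is the $G$-algebra $\mathrm H^*(\mathcal C)$. Let $\mu$ be its multiplication. Through $\mathcal E\to\mathcal A$, we regard $\mathcal H^*$ as a graded algebra with components in $\mathcal A$.

Since $\mathcal E$ is semisimple, we can lift each $\mathcal H^q$ to the cocycles of $\Gamma I^\bullet$. This gives a homotopy equivalence $\bigoplus_q\mathcal H^q[-q]\to\Gamma I^\bullet$. Composing with $\Gamma I^\bullet\subset I^\bullet$ gives classes $\beta_q\in\operatorname{Ext}^q_{\mathcal B}(\mathcal H^q,\mathbf 1)$. They satisfy
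$$\beta_q\otimes\beta_r=\beta_{q+r}\circ\mu.\tag{7}$$
Indeed, both sides are represented by morphisms in $\mathcal E$ from $\mathcal H^q\otimes\mathcal H^r$ to the cocycles of $\Gamma I^\bullet$ that lift $\mu$. Two such lifts are homotopic, by semisimplicity.

Let $P_\bullet\to X$ be a projective resolution in $\mathcal A$. By Lemma 5.1,
$$\operatorname{Ext}^{>0}_{\mathcal B}(P_i,I^j)=\operatorname{Ext}^{>0}_{\mathcal B}(\mathbf 1,I^j\otimes P_i^*)=0 .$$
Hence $\operatorname{Ext}^*_{\mathcal B}(X,\mathbf 1)$ is computed by the total complex of
$$\operatorname{Hom}_{\mathcal B}(P_\bullet,I^\bullet)=\operatorname{Hom}_{\mathcal A}(P_\bullet,\Gamma I^\bullet).$$
We obtain an isomorphism
$$\bigoplus_q\operatorname{Ext}^{n-q}_{\mathcal A}(X,\mathcal H^q)\xrightarrow{\ \sim\ }\operatorname{Ext}^n_{\mathcal B}(X,\mathbf 1),\qquad(\alpha_q)\mapsto\sum_q\beta_q\circ\alpha_q.\tag{8}$$
Dualizing $X$ gives part 2 of Theorem B. By (7),
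$$(\beta_q\alpha)\otimes(\beta_r\alpha')=\pm\,\beta_{q+r}\,\mu\,(\alpha\otimes\alpha').$$
So the grading by $q$ in (8) is compatible with cup products.

For $X=\mathbf 1$, the map $\mathrm H^*(\mathcal A)\otimes\mathrm H^*(\mathcal C)^G\to\mathrm H^*(\mathcal B)$ is an isomorphism onto the summand $\mathrm H^*(\mathcal A,(\mathcal H^*)^G)$ of (8). If $\mathcal A$ and $\mathcal C$ have fgc, this map is also finite by Step 4, and $\mathrm H^*(\mathcal C)$ is finite over its invariants. The statement on Krull dimensions follows.

### Step 6. If $\mathcal B$ has fgc, so do $\mathcal A$ and $\mathcal C$

For $X\in\mathcal A$, write (8) as $\operatorname{Ext}^*_{\mathcal B}(X,\mathbf 1)=\bigoplus_{q\ge0}N_q$. This module is isomorphic to $\mathrm H^*(\mathcal B,X^*)$, so it is noetherian. We have $N_0\cong\mathrm H^*(\mathcal A,X^*)$, and the $q=0$ part of $\mathrm H^*(\mathcal B)$ is $\mathrm H^*(\mathcal A)$.

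Each $\mathrm H^*(\mathcal A)$-submodule $N\subset N_0$ gives an $\mathrm H^*(\mathcal B)$-submodule $N\oplus\bigoplus_{q>0}N_q$, and this assignment preserves strict inclusions. So $N_0$ is noetherian, and $\mathcal A$ has fgc.

Now let $Y\in\mathcal C$, and let $W\in\mathcal B_R$ correspond to $R\boxtimes Y$ under (5). The free-module adjunction and the Künneth formula give
$$\mathrm H^*(\mathcal B,W)=\operatorname{Ext}^*_{\mathcal B_R}(R,W)=\operatorname{Ext}^*_{\mathcal M}(R,R)\otimes\mathrm H^*(\mathcal C,Y).$$
Here $\mathrm H^*(\mathcal B)$ acts through a ring map to $\operatorname{Ext}^*_{\mathcal M}(R,R)\otimes\mathrm H^*(\mathcal C)$. Each $\mathrm H^*(\mathcal C)$-submodule $N\subset\mathrm H^*(\mathcal C,Y)$ therefore gives an $\mathrm H^*(\mathcal B)$-submodule $\operatorname{Ext}^*_{\mathcal M}(R,R)\otimes N$, again preserving strict inclusions. So $\mathcal C$ has fgc. This proves Theorem B. ∎

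### Proof of Theorem A

Take $\mathcal A=\operatorname{Rep}L$, $\mathcal B=\operatorname{Rep}H$, $\mathcal C=\operatorname{Rep}K$ and $\mathcal M=\mathrm{Vec}$. Up to reversing the tensor product, $\mathcal D$ is $\operatorname{Rep}L^*$. By (3), the hypotheses of Theorem B say exactly that $\mathrm{HZ}(K)$ and $\mathrm{HC}(L)$ are semisimple. The dimensions of these two Hopf algebras divide $\dim H$, and a finite group scheme of order invertible in $k$ is reduced and linearly reductive. Part 1 follows.

In this setting $\Theta:\mathcal P\to\mathcal C$ is restriction to $K$, and $\Gamma V=V^K$. So $\mathcal H^q$ is $\mathrm H^q(K,k)$ with its usual $L$-action, and $\mathcal H^q\otimes X=\mathrm H^q(K,X)$. By Theorem B, the $E_2$-page and the abutment have the same finite dimension in each total degree. Hence all differentials vanish. ∎

## 6. Proof of Theorem C

### Central extensions

The strategy follows Kudo's transgression theorem, as used in [Wi]. We replace Steenrod operations, which require cocommutativity, by divided powers.

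Let $K$ be central in $H$, and let $K_0$ be the local factor of the commutative algebra $K$ at the counit. By the structure theorem for finite connected group schemes [Wa, §14.4],
$$K_0\cong k[z_1,\dots,z_n]/(z_1^{q_1},\dots,z_n^{q_n}),$$
where each $q_i>1$ is a power of $p$. So $\mathrm H^*(K)$ is a tensor product of $n$ algebras. The $i$-th is one-dimensional in every degree and finite over a polynomial ring $k[x_i]$ with $\deg x_i=2$.

The algebra $H_0=H\otimes_KK_0$ is a direct factor of $H$ and is free over $K_0$. The map $H_0\to L$ has nilpotent kernel. Hence every simple $H$-module with nonzero cohomology is an $L$-module.

**Claim.** *For each $i$, some power $x_i^{p^r}$ is the restriction of a class in $\mathrm H^*(H)$.*

Let $T\to k$ be Tate's resolution over $K_0$ [Ta]. It is the graded commutative dg $K_0$-algebra with exterior variables $e_j$ of degree $1$ and divided power variables $t_j$ of degree $2$, where
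$$de_j=z_j,\qquad dt_j^{(m)}=z_j^{q_j-1}e_jt_j^{(m-1)}.$$
The algebra $\overline T=k\otimes_{K_0}T$ has zero differential and equals $\operatorname{Tor}^{K_0}_*(k,k)$.

Since $K_0$ is central, $\widetilde L=H_0\otimes_{K_0}T$ is a dg algebra. By freeness, $\widetilde L\to L$ is a quasi-isomorphism. Moreover, $\widetilde L\otimes^{\mathbf L}_{H_0}k=\overline T$, on which $\widetilde L$ acts through the algebra surjection $\widetilde L\to\overline T$. Computing Ext in the derived category of dg $\widetilde L$-modules, we get
$$\mathrm H^*(L)=\operatorname{Ext}^*_{\widetilde L}(k,k),\qquad \mathrm H^*(H)=\operatorname{Ext}^*_{\widetilde L}(\overline T,k).$$
Restriction to $K$ sends a morphism $\overline T\to k[m]$ to the functional on $\operatorname{Tor}^{K_0}_m(k,k)$ that it induces in homology.

Let $\overline T^+$ be the augmentation ideal. The sequence $0\to\overline T^+\to\overline T\to k\to0$ gives an exact sequence, compatible with composition by $\mathrm H^*(L)$:
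$$\mathrm H^m(H)\to\operatorname{Ext}^m_{\widetilde L}(\overline T^+,k)\xrightarrow{\ \partial\ }\mathrm H^{m+1}(L).$$
Let $c_r:\overline T^+\to k[2p^r]$ extract the coefficient of $t_i^{(p^r)}$ in the monomial basis. Since $\binom{p^r}{j}=0$ in $k$ for $0<j<p^r$, the map $c_r$ kills $(\overline T^+)^2$. So it is a map of dg $\widetilde L$-modules.

The ring $\mathrm H^*(L)$ is noetherian. Hence for some $r$,
$$\partial c_r=\sum_{s<r}a_s\,\partial c_s,$$
with $a_s\in\mathrm H^*(L)$ of positive even degree $2p^r-2p^s$. Thus $c_r-\sum_{s<r}a_sc_s$ lifts to a class $\xi_i\in\mathrm H^{2p^r}(H)$.

Each $a_s:k\to k[2p^r-2p^s]$ is zero on homology. So $\xi_i$ induces the functional $c_r$ on homology. This functional is a nonzero multiple of $x_i^{p^r}$, because the $i$-th Künneth factor is one-dimensional in degree $2p^r$. The Claim is proved.

Now let $W$ be an $L$-module. Since $K$ is central, the Lyndon–Hochschild–Serre spectral sequence reads
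$$E_2(W)=\mathrm H^*(L,W)\otimes\mathrm H^*(K)\ \Rightarrow\ \mathrm H^*(H,W).$$
It is a module over the spectral sequence for $k$. The subalgebra of $E_2(k)$ generated by $\mathrm H^*(L)$ and the restrictions of $\xi_1,\dots,\xi_n$ is noetherian and consists of permanent cycles. The module $E_2(W)$ is finitely generated over it, and hence so is its subquotient $E_\infty(W)$.

It follows, as in [FS, Lemma 1.6], that $\mathrm H^*(H,W)$ is finite over the finitely generated subalgebra of $\mathrm H^*(H)$ generated by the inflated classes and the $\xi_i$. This covers every simple $H$-module with nonzero cohomology, so $H$ has fgc. Part 1 is proved.

### The remaining statements

For part 2, use the notation of §3. By Corollary 3.2, $H'/\!/Z$ has fgc. Since $Z$ is central in $H'$, part 1 shows that $H'$ has fgc. By Corollary 3.2 again, so does $H$.

Finally, let $H\ne k$ be $\mathbb N$-graded with degree-zero part $k$. Its elements of least positive degree are primitive. Choose a nonzero homogeneous primitive element $z$ of maximal degree.

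Suppose $z$ is not central, and let $a$ be homogeneous of least degree with $[z,a]\ne0$. Then
$$\Delta[z,a]=[z\otimes1+1\otimes z,\ \Delta a]=[z,a]\otimes1+1\otimes[z,a].$$
So $[z,a]$ is a nonzero primitive element of larger degree than $z$, a contradiction. Hence $k[z]$ is a central Hopf subalgebra. The quotient $H/\!/k[z]$ is graded, has degree-zero part $k$, and has smaller dimension. Part 1 and induction show that $H$ has fgc. ∎

## References

[AAPW] N. Andruskiewitsch, I. Angiono, J. Pevtsova, S. Witherspoon, *Cohomology rings of finite-dimensional pointed Hopf algebras over abelian groups*, Res. Math. Sci. 9 (2022).

[A+] N. Andruskiewitsch et al., *On the finite generation of the cohomology of bosonizations*, arXiv:2506.05267.

[AN] N. Andruskiewitsch, S. Natale, *On the finite generation of the cohomology of abelian extensions of Hopf algebras*, Doc. Math. 31 (2026), 401–433.

[BG] T. Basak, S. Gelaki, *Exact factorizations and extensions of finite tensor categories*, J. Algebra 631 (2023), 46–71.

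[Be] P. A. Bergh, *On the cohomology of finite tensor categories*, arXiv:2604.20491.

[CK] A. Chirvasitu, P. Kasprzak, *On the Hopf (co)center of a Hopf algebra*, arXiv:1512.03749.

[EG] P. Etingof, S. Gelaki, *Exact sequences of tensor categories with respect to a module category*, Adv. Math. 308 (2017); arXiv:1504.01300.

[EGNO] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, Amer. Math. Soc., 2015.

[ENO] P. Etingof, D. Nikshych, V. Ostrik, *Twisted Deligne products of semisimple tensor categories*, arXiv:2607.19560.

[EO] P. Etingof, V. Ostrik, *Finite tensor categories*, Mosc. Math. J. 4 (2004), 627–654.

[FS] E. Friedlander, A. Suslin, *Cohomology of finite group schemes over a field*, Invent. Math. 127 (1997), 209–270.

[Mo] S. Montgomery, *Hopf Algebras and Their Actions on Rings*, CBMS 82, Amer. Math. Soc., 1993.

[MPP] M. Müller, H. M. Peña Pollastri, J. Plavnik, *On bicrossed product of fusion categories and exact factorizations*, arXiv:2405.10207.

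[Ne] C. Negron, *Finite generation of cohomology for Drinfeld doubles of finite group schemes*, Selecta Math. 27 (2021); arXiv:2005.14106.

[NP] C. Negron, J. Plavnik, *Cohomology of finite tensor categories: duality and Drinfeld centers*, Trans. Amer. Math. Soc. 375 (2022), 2069–2112.

[NWW] V. C. Nguyen, X. Wang, S. Witherspoon, *New approaches to finite generation of cohomology rings*, arXiv:1911.04552.

[Sc] P. Schauenburg, *The monoidal center construction and bimodules*, J. Pure Appl. Algebra 158 (2001), 325–346.

[Sh] K. Shimizu, *Non-degeneracy conditions for braided finite tensor categories*, Adv. Math. 355 (2019); arXiv:1602.06534.

[Ta] J. Tate, *Homology of Noetherian rings and local rings*, Illinois J. Math. 1 (1957), 14–27.

[Wa] W. Waterhouse, *Introduction to Affine Group Schemes*, Springer, 1979.

[Wi] C. Wilkerson, *The cohomology algebras of finite dimensional Hopf algebras*, Trans. Amer. Math. Soc. 264 (1981), 137–150.
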